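\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title[Global conservative solutions of the Kirchhoff equation]{Global Conservative Solutions of the Kirchhoff Equation for Almost All Finite Energy Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kirchhoff's quasilinear wave equation has a global, strongly continuous, energy conserving solution for almost every initial datum in the energy space $H^1\times L^2$, with no restriction on size. More precisely, on every line parallel to one fixed vector, the exceptional data have Lebesgue measure zero. This holds on $\R^n$, on $\mathbb T^n$, and for vector valued displacements on an arbitrary domain. The proof has two parts. A modified energy, built from the square root of a determinant, shows that no energy escapes to infinite frequency while the tension is bounded in a scale invariant Besov space, or grows very slowly beyond it. A sum rule of Szeg\H{o} type then shows that for typical data the energy bound itself provides this control. We do not prove uniqueness.
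\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{eq:K}
u''+m(\norm{A^{1/2}u}^2)Au=0,\qquad (u,u')(0)=(u_0,u_1),
\end{equation}
where $A\ge0$ is a self-adjoint operator on a real Hilbert space $\cH$. Kirchhoff's model has $A=-\Delta$ and $m(\sigma)=1+\sigma$. With $M(\sigma)=\int_0^\sigma m$, the energy
\[
\cE=\norm{u'}^2+M(\norm{A^{1/2}u}^2)
\]
is formally conserved, and it is finite on the energy space $\cX=\dom A^{1/2}\times\cH$. On $\R^n$ this space is $H^1\times L^2$, and $\cE$ is invariant under the scaling of the equation. We call $u$ a \emph{conservative solution} if $(u,u')$ is continuous with values in $\cX$, the equation holds in the dual of $\dom A^{1/2}$, and $\cE$ is constant.

Existence for data in $\cX$, even for a short time, is an old problem \cite{GG09,CKV}. The energy keeps approximate solutions bounded, but it does not stop part of the energy from moving to infinite frequency, and then the nonlinearity does not pass to the limit. Our main result, Theorem \ref{thm:ae}, gives a conservative solution for almost every datum, of any size and for all time.

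We assume that $m\in C^2([0,\infty))$ and
\begin{equation}\label{eq:m}
m'(\sigma)>0,\qquad \sigma m'(\sigma)<2m(\sigma)\qquad(\sigma\ge0).
\end{equation}
This includes Kirchhoff's model. Only the values $\sigma\le M^{-1}(\cE)$ matter, so for small energy it also includes every $C^2$ function with $m(0)>0$ and $m'(0)>0$. For the existence results we also assume that there are $\ell\ge1$ and points $0<\lambda_1<\lambda_2<\cdots$, with $\lambda_1\le\ell$ and $\ell^{-1}\le\lambda_{k+1}-\lambda_k\le\ell$, such that
\begin{equation}\label{eq:A}
\text{each $\lambda_k$ is a multiple eigenvalue of $A^{1/2}$ or lies in its essential spectrum.}
\end{equation}
The Laplacians on $\R^n$ and $\mathbb T^n$ satisfy this. So does the Dirichlet Laplacian on any nonempty open set, acting on functions with values in $\mathbb C\cong\R^2$, such as the transverse displacement of a string in space. Indeed, the quasimodes $e^{i\lambda x_1}\phi(x)$ with $\phi\in C_c^\infty$ show that the spectrum of $A^{1/2}$ has bounded gaps.

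\subsection{Related Work}

Local well-posedness of \eqref{eq:K} is classical in $H^{3/2}\times H^{1/2}$ \cite{AP}. Global solutions are known for analytic and quasi-analytic data \cite{Bernstein,Nishihara}, for small decaying data on the line \cite{GH}, and for lacunary data \cite{Manfrin}; the survey \cite{GG09} describes many extensions. Longer lifespans for small data on tori are obtained in \cite{BH}. In the opposite direction, the preprint \cite{GG26} constructs blow-up for a forced equation with a specially designed $m$.

Much less is known below $H^{3/2}\times H^{1/2}$. Martinez \cite{Martinez} adapted the modified energy method of \cite{HITW} to \eqref{eq:K}, and obtained local weak solutions for compactly supported data in $H^{5/4}\times H^{1/4}$ of small energy. That paper is our starting point. We take from it the idea of freezing the nonlinearity at a value determined by the lower spatial frequencies. In the energy space itself, Ghisi and Gobbino \cite{GG22} constructed global solutions for highly lacunary data.

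Campos, Killip and Vi\c{s}an \cite{CKV} recently constructed global solutions in $C(\R;\cX)$ for all data, without uniqueness, in the exceptional case $m(\sigma)=(1\pm\sigma)^{-2}$. There the equation has infinitely many conservation laws \cite{BM}, with a generating function and a Lax pair \cite{CKV,BHMP1,BHMP2}. Our quantity $D^2$ below is a variant of that generating function. For Kirchhoff's model it is not conserved, and controlling its drift is the main work of this paper. The outcome is an analogue of the existence theorem of \cite{CKV}, for Kirchhoff's model and almost every datum.

Two further ingredients come from elsewhere. Lemma \ref{lem:sum} is an elementary, one-sided form of the Szeg\H{o} theorem for strings of Bessonov and Denisov \cite{BD}. The scheme of Section \ref{sec:cascade}, a backward uniqueness estimate summed over widely separated scales, is in the spirit of the work on critically bounded Navier--Stokes flows in \cite{ESS,Tao}.

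\subsection{Results and Heuristics}

We first describe the possible limits of approximate solutions. Fix $H>0$. For $S,P\ge0$ with $P+M(S)\le H$, let $\Sigma(S,P)$ be the unique $\sigma\ge S$ such that
\begin{equation}\label{eq:Sigma}
P+m(\sigma)(\sigma-S)+M(\sigma)=H.
\end{equation}
The left side has derivative at least $2m(0)$ in $\sigma\ge S$, so $\Sigma$ is well defined and $C^1$.

\begin{definition}
A \emph{relaxed solution at level $H$} on a compact interval $I$ is a weakly continuous path $(u,u'):I\to\cX$ with $\cE\le H$ which solves $u''+\rho Au=0$, where
\[
\rho=m(\sigma),\qquad \sigma=\Sigma(S,P),\qquad S=\norm{A^{1/2}u}^2,\qquad P=\norm{u'}^2.
\]
\end{definition}

The missing energy $H-\cE$ sits at infinite frequency and still contributes to the tension $\rho$. If $\cE=H$, then $\sigma=S$ and we recover \eqref{eq:K}. We measure the oscillation of the tension at frequency $2^j$ by
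\[
K_j(\rho;I)=\inf_{h\in W^{1,2}(I)}\int_I 2^j|\rho-h|^2+2^{-j}|h'|^2\,dt .
\]
Thus $\sup_jK_j<\infty$ means that $\rho$ lies in the scale invariant space $B^{1/2}_{2,\infty}(I)$. Let $\log^*J$ be the number of times $\log_2$ must be applied to $J$ to reach a number $\le1$. The other results rest on the following criterion.

\begin{theorem}\label{thm:cascade}
Assume \eqref{eq:m}. Let $u$ be a relaxed solution at level $H$ on $I$, with $\cE=H$ at the left endpoint. If
\begin{equation}\label{eq:crit}
\liminf_{J\to\infty}\frac1{J\log^*J}\sum_{j=1}^JK_j(\rho;I)=0,
\end{equation}
then $u$ is a conservative solution of \eqref{eq:K} on $I$.
\end{theorem}

Next we give a condition on the data which guarantees \eqref{eq:crit}. Using \eqref{eq:A}, fix orthonormal vectors $\psi_k^1,\psi_k^2$ in the spectral subspace of $A^{1/2}$ for the interval $|\lambda-\lambda_k|<\frac12\min(\lambda_1,\ell^{-1})e^{-k^2}$. These intervals are disjoint. To a datum $(u_0,u_1)$ we attach the matrices
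\[
U_k=\begin{pmatrix}\ip{A^{1/2}u_0}{\psi_k^1}&\ip{A^{1/2}u_0}{\psi_k^2}\\ \ip{u_1}{\psi_k^1}&\ip{u_1}{\psi_k^2}\end{pmatrix}.
\]

\begin{definition}
A datum in $\cX$ is \emph{thick} if, for some $k_0$, we have $\inf_{k\ge k_0}k^8|\det U_k|>0$ and
\[
\liminf_{J\to\infty}\frac{\log(2+\fS_J)}{\log^*J}=0,\qquad\text{where}\quad
\fS_J=\frac1J\sum_{k=k_0}^{2^J}\frac1k\big(kJ|\det U_k|\big)^{-1/3}.
\]
\end{definition}

This is only a lower bound on the spectrum of the datum.

\begin{theorem}\label{thm:thick}
Assume \eqref{eq:m} and \eqref{eq:A}. For every thick datum, \eqref{eq:K} has a conservative solution on all of $\R$.
\end{theorem}

\begin{theorem}\label{thm:ae}
Assume \eqref{eq:m} and \eqref{eq:A}. There is $y\in\cX$, depending only on $A$, with the following property. For every $x\in\cX$ and almost every $\theta\in\R$, the datum $x+\theta y$ is thick, and hence has a global conservative solution. If $x\in\dom A\times\dom A^{1/2}$, this holds for every $\theta\neq0$.
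\end{theorem}

In particular, the data with a global conservative solution are prevalent in $\cX$, in the sense of \cite{HSY}.

The mechanism is as follows. The flux of energy through frequency $2^j$ is cubic in the oscillation of $\rho$, so it is $O(K_j)$. This would prove Theorem \ref{thm:cascade} if $K_j\to0$, but for bounded $K_j$ it leaves room for a self-similar cascade. To exclude one, we use the sign of $m'$. When $m'>0$, energy at frequency $\lambda$ destabilizes frequencies just above $\lambda$, and not those just below. As a result, a dyadic block can be emptied only with help from the blocks below it. A cascade of finite energy through very many blocks must leave most of them almost empty, so the lower blocks are called upon repeatedly, over longer and longer ranges. Each range adds a fixed amount to the average of $K_j$, and about $\log^*J$ ranges fit into $J$ blocks.

For Theorem \ref{thm:thick}, the point is that oscillation of $\rho$ amplifies linear waves on average over frequency. Thick data occupy all frequencies, so the total energy limits this amplification, and with it the oscillation.

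\subsection{Outline}

Section \ref{sec:energy} constructs the modified energies, and Section \ref{sec:cascade} uses them to prove Theorem \ref{thm:cascade}. Section \ref{sec:global} proves Theorems \ref{thm:thick} and \ref{thm:ae}. Section \ref{sec:remarks} records what remains open. Two technical lemmas are proved in the appendix, Section \ref{sec:app}.

\subsection{Notation}

Primes denote time derivatives, except on $m$ and $\Psi$. In Sections \ref{sec:energy}, \ref{sec:cascade} and \ref{app:static}, implicit constants depend only on $m$ and $H$. For complex $f$, the expression $\ip{f(A)p}{q}$ is the integral of $f$ against the real spectral measure of $p,q$.

We write $\mathcal D=\{\zeta\ne0:|\arg\zeta|\le3\pi/4\}$. The contour $\Gamma$ comes from infinity along $\arg\zeta=-3\pi/4$, follows the unit circle through $1$, and leaves along $\arg\zeta=3\pi/4$. For bounded holomorphic $F$ on $\mathcal D$ and $s>0$, put
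\[
\widehat F(s)=\frac1{2\pi is}\int_\Gamma e^{\zeta}F(\zeta/s)\,d\zeta .
\]
This is the inverse Laplace transform. It sends constants to $0$ and $(\mu+\zeta)^{-1}$ to $e^{-s\mu}$.

\section{The Modified Energies}\label{sec:energy}

Let $u$ be a relaxed solution at level $H$ on $I$. Set $p=A^{1/2}u$ and $q=u'$, so that
\[
p'=A^{1/2}q,\qquad q'=-\rho A^{1/2}p .
\]
The quadratic expressions that we differentiate below are Lipschitz in time. Their derivatives are computed by inserting a bounded spectral projection and removing it in the integrated identity.

\subsection{Construction}

Put $\Psi(\varsigma)=H-M(\varsigma)-\varsigma m(\varsigma)$. Then \eqref{eq:Sigma} reads
\begin{equation}\label{eq:Psi}
P-m(\sigma)S=\Psi(\sigma).
\end{equation}
Let $R(S,P)=\sqrt{m(\Sigma)}\,(\Sigma-S)$. From \eqref{eq:Sigma} and its differential we get
\begin{equation}\label{eq:R}
R\sim H-P-M(S),\qquad dR=-\frac{m(\Sigma)\,dS+dP}{2\sqrt{m(\Sigma)}} .
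\end{equation}
With $s_j=4^{-j}$, define the low frequency quantities
\[
S_j=\norm{e^{-2s_jA}p}^2,\quad P_j=\norm{e^{-2s_jA}q}^2,\quad \sigma_j=\Sigma(S_j,P_j),\quad \rho_j=m(\sigma_j),\quad R_j=R(S_j,P_j).
\]
Thus $R_j$ measures the energy above frequency $2^j$, including infinity. By \eqref{eq:R} it is nonincreasing in $j$.

Let $dE(\lambda)$ be the sum of the spectral measures of $p$ and $q$ for $A^{1/2}$. Its mass is $\lesssim1$. For $j\in\mathbb Z$, writing $x=2^{-j}\lambda$, put
\[
B_j=\int x^2e^{-x^2}dE,\qquad e_j=\int\frac{x}{1+x^2}\,dE,\qquad e_j^-=\int xe^{-4x^2}dE\le e_j .
\]
Comparing the integrands gives
\begin{equation}\label{eq:B}
\sum_{j}B_j\lesssim1,\qquad e_j^-\lesssim\sum_{i\le j}2^{i-j}B_{i-1}.
\end{equation}
Since $|S_j'|\le2^je_j^-$ and $P_j'=-\rho S_j'$, we also have
\begin{equation}\label{eq:sigmaj}
|\sigma_j'|\lesssim2^je_j^- .
\end{equation}

\begin{definition}
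Fix $j\ge1$, and let
\[
a=\sigma_j+\frac{2\rho_j}{m'(\sigma_j)},\qquad b=\Psi(\sigma_j)+\rho_ja,\qquad \alpha=\sqrt{\rho_j}\,(a-\sigma_j).
\]
For $\zeta\in\mathcal D$ define
\[
X=a-\Big\langle\frac{\zeta}{A+\zeta}p,p\Big\rangle,\qquad
Y=b-\Big\langle\frac{\zeta}{A+\zeta}q,q\Big\rangle,\qquad
V=\Big\langle\frac{A^{1/2}}{A+\zeta}p,q\Big\rangle,
\]
and $D=\sqrt{XY+\zeta V^2}$, with $D>0$ for $\zeta>0$. The \emph{modified energy at frequency $2^j$} is
\[
\Phi_j=s_j\widehat D(s_j).
\]
\end{definition}

The next lemma concerns a fixed time and is proved in Section \ref{app:static}. It is here that the sign of $m'$ enters.

\begin{lemma}\label{lem:static}
The function $D$ is well defined and holomorphic, and $\widehat D$ is nonnegative, nonincreasing and log-convex. Moreover:
\begin{enumerate}
\item[(a)] On $\mathcal D$ we have $|X|+|Y|+|\zeta|^{1/2}|V|\lesssim1$, $|D|\gtrsim1$ and $|Y+\rho_jX+2\sqrt{\rho_j}D|\gtrsim1$.
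\item[(b)] With $\beta(s)=\int\lambda^2e^{-s\lambda^2}dE$, we have $\beta(2s)\lesssim\widehat D(s)\lesssim\beta(s/2)$. In particular,
\[
B_{j-1}\lesssim\Phi_j\lesssim B_{j+1}.
\]
\item[(c)] For $0<\eps\le1/2$, we have $\big|(\zeta V/D)^{\wedge}(s)\big|\lesssim\eps^{-3/4}s^{-1/2}\widehat D((1-\eps)s)$.
\end{enumerate}
\end{lemma}

\subsection{The Time Derivative}

\begin{proposition}\label{prop:identity}
We have
\begin{equation}\label{eq:identity}
(D-\alpha)'=a'Z+G\,\frac{\zeta V}{D},
\end{equation}
where $G$ does not depend on $\zeta$, and
\[
|a'|\lesssim2^je_j^-,\qquad |G|\lesssim|\sigma-\sigma_j|^2,\qquad |Z|\lesssim|Y-\rho_jX|^2+|\zeta||V|^2 .
\]
\end{proposition}

\begin{proof}
The equation and \eqref{eq:Psi} give
\[
X'=a'-2\zeta V,\qquad Y'=b'+2\zeta\rho V,\qquad V'=Y-\rho X+G,
\]
where $G=m(\sigma)a-b+\Psi(\sigma)$. Therefore $(D^2)'=a'Y+b'X+2G\zeta V$.

The value of $a$ was chosen so that $m'(\sigma_j)a+\Psi'(\sigma_j)=0$. Hence $G$, as a function of $\sigma$, vanishes to second order at $\sigma_j$, and $b'=\rho_ja'$. Differentiating $\alpha$ gives $\alpha'=\sqrt{\rho_j}\,a'$. So \eqref{eq:identity} holds with
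\[
Z=\frac{Y+\rho_jX}{2D}-\sqrt{\rho_j}=\frac{(Y-\rho_jX)^2-4\rho_j\zeta V^2}{2D\,(Y+\rho_jX+2\sqrt{\rho_j}D)} .
\]
The bounds follow from Lemma \ref{lem:static}(a) and \eqref{eq:sigmaj}.
\end{proof}

The size of the errors is recorded by the rate
\[
\omega_j(t)=2^j\Big(|\sigma-\sigma_j|^2+|Z(4^j)|+\int_\Gamma|e^\zeta Z(4^j\zeta)|\,|d\zeta|\Big),\qquad \Omega_j=1+\int_I\omega_j\,dt .
\]

\begin{proposition}\label{prop:rate}
$\Omega_j\lesssim1+K_j(\rho;I)$.
\end{proposition}

\begin{proof}
Truncating a near minimizer $h$ for $K_j$ and composing with $m^{-1}$, we obtain $\tilde\sigma:I\to[0,M^{-1}(H)]$ with
\[
\int_I|\sigma-\tilde\sigma|^2+4^{-j}|\tilde\sigma'|^2\,dt\lesssim\kappa:=2^{-j}(1+K_j).
\]
For $0\le\varsigma\le M^{-1}(H)$ let
\[
W_\varsigma=\Psi(\varsigma)-\Big\langle\frac{\zeta}{A+\zeta}q,q\Big\rangle+m(\varsigma)\Big\langle\frac{\zeta}{A+\zeta}p,p\Big\rangle .
\]
This is bounded and Lipschitz in $\varsigma$, uniformly on $\mathcal D$. Also $W_\sigma=V'$ and $W_{\sigma_j}=Y-\rho_jX$. For $w=W_{\tilde\sigma}$ we have $w'=2\zeta(\rho+m(\tilde\sigma))V+O(|\tilde\sigma'|)$, and so
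\[
(\overline Vw)'=|w|^2+2\zeta(\rho+m(\tilde\sigma))|V|^2+O\big(|\sigma-\tilde\sigma||w|+|\tilde\sigma'||V|\big).
\]
Multiply by $e^{-\frac i2\arg\zeta}$, take real parts and integrate. The boundary terms are $O(|\zeta|^{-1/2})$. By Cauchy--Schwarz,
\begin{equation}\label{eq:L2}
\int_I|w|^2+|\zeta||V|^2\,dt\lesssim\kappa\qquad(\zeta\in\mathcal D,\ |\zeta|\ge4^j).
\end{equation}
The same bound then holds with $W_\sigma$ in place of $w$. Next, by residues,
\[
\frac1{2\pi i}\int_\Gamma e^{4\zeta}W_\sigma(4^j\zeta)\frac{d\zeta}\zeta=H-\big[P_j+m(\sigma)(\sigma-S_j)+M(\sigma)\big].
\]
The bracket equals $H$ when $\sigma$ is replaced by $\sigma_j$, and both $\sigma$ and $\sigma_j$ are at least $S_j$. So the right side has modulus at least $2m(0)|\sigma-\sigma_j|$, which gives $\int_I|\sigma-\sigma_j|^2\lesssim\kappa$. Hence \eqref{eq:L2} also holds with $W_{\sigma_j}$ in place of $w$. Therefore $\int_I|Z(\zeta)|\,dt\lesssim\kappa$ for the same $\zeta$, and the claim follows.
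\end{proof}

\subsection{The Energy Estimates}

\begin{proposition}\label{prop:energy}
For $j\ge1$, $d\ge4$ and $[t_1,t_2]\subset I$, we have
\begin{align}
|\Phi_j'|&\lesssim\omega_j\,(e_j^-+\Phi_{j+2}),\label{eq:twosided}\\
|\Phi_j'|&\lesssim\omega_j\,\big(e_j^-+d^{3/4}(\Phi_j+2^{-d})\big),\label{eq:onesided}\\
|R_j(t_2)-R_j(t_1)|&\lesssim\Omega_j\sup_{[t_1,t_2]}e_j .\label{eq:flux}
\end{align}
\end{proposition}

The essential estimate is \eqref{eq:onesided}: no higher modified energy appears on its right side, and the loss is $o(d)$.

\begin{proof}
Transform \eqref{eq:identity} and use Lemma \ref{lem:static}(c). This gives
\[
|\Phi_j'|\lesssim\omega_j\big(e_j^-+\eps^{-3/4}s_j\widehat D((1-\eps)s_j)\big).
\]
By Lemma \ref{lem:static}(b), $s_j\widehat D(s_j/2)\lesssim B_{j+1}\lesssim\min(1,\Phi_{j+2})$. Taking $\eps=1/2$ proves \eqref{eq:twosided}. Taking $\eps=1/d$ proves \eqref{eq:onesided}, since log-convexity gives
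\[
s_j\widehat D((1-\tfrac1d)s_j)\le\Phi_j^{1-2/d}\big(s_j\widehat D(s_j/2)\big)^{2/d}\lesssim\Phi_j^{1-2/d}\le4(\Phi_j+2^{-d}).
\]

For \eqref{eq:flux}, take $\zeta=4^j$. Then $X=a-S_j+O(e_j)$, $Y=b-P_j+O(e_j)$ and $|V|\lesssim2^{-j}e_j$. Applying \eqref{eq:Psi} to $(S_j,P_j)$ gives $b-P_j=\rho_j(a-S_j)$. Hence
\[
D(4^j)=\sqrt{\rho_j}\,(a-S_j)+O(e_j)=\alpha+R_j+O(e_j).
\]
By \eqref{eq:identity}, $|(D(4^j)-\alpha)'|\lesssim\omega_je_j$. Integrating proves \eqref{eq:flux}.
\end{proof}

\section{Absence of the Energy Cascade}\label{sec:cascade}

For integers $4\le d<J$, consider the weighted energy in the $d$ blocks below $2^J$,
\[
\Theta_{J,d}=2^{-d}+\sum_{j=J-d}^J2^{j-J}\Phi_j .
\]
The following estimate of backward uniqueness type shows that emptying block $J$ has a cost in the blocks below it.

\begin{lemma}\label{lem:backward}
For $[t_1,t_2]\subset I$,
\[
\Big|\log\frac{\Theta_{J,d}(t_1)}{\Theta_{J,d}(t_2)}\Big|\lesssim\sum_{j=J-d}^J\int_{t_1}^{t_2}\omega_j\,dt+d^{3/4}(\Omega_{J-1}+\Omega_J).
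\]
\end{lemma}

\begin{proof}
For $J-d\le j\le J$, \eqref{eq:B} and Lemma \ref{lem:static}(b) give $2^{j-J}e_j^-\lesssim\Theta_{J,d}$. Here the terms with $i<J-d$ are absorbed by $2^{-d}$. For $j\le J-2$ we also have $2^{j-J}\Phi_{j+2}\le\Theta_{J,d}$. Use \eqref{eq:twosided} for $j\le J-2$, and \eqref{eq:onesided} for $j=J-1$ and $j=J$. Then
\[
|\Theta_{J,d}'|\lesssim\Big(\sum_{j=J-d}^J\omega_j+d^{3/4}(\omega_{J-1}+\omega_J)\Big)\Theta_{J,d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cascade}]
It suffices to prove that $\max_IR_j\to0$. Indeed, by \eqref{eq:R} and $\cE\le H$, this implies $\cE\equiv H$, and $S_j\to S$, $P_j\to P$ uniformly on $I$. Then the continuous paths $e^{-2s_jA}(p,q)$ converge uniformly to $(p,q)$, so $u$ is conservative.

Suppose that $\max_IR_j\not\to0$. By monotonicity in $j$, there is $\eps\in(0,1)$ with $\max_IR_j\ge3\eps$ for all $j$. At the left endpoint we have $R_j<\eps$ for all $j\ge j_0$, for some $j_0$. By \eqref{eq:crit} and Proposition \ref{prop:rate}, along a sequence $L\to\infty$ we have
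\[
1\le\bar\Omega:=\frac1L\sum_{j=1}^L\Omega_j=o(\log^*L).
\]
We use two large constants $C_1,C_2$, which depend only on $m$ and $H$. The implicit constants below do not depend on $C_1$, $C_2$, $\eps$ or $L$.

\emph{Step 1: times and ranges.} Let $r_*=\lceil C_1\bar\Omega\rceil$. For $j\ge j_0$ and $1\le r\le r_*+1$, let $\tau_j^r$ be the first time at which $R_j=\eps(1+r/r_*)$. These times exist, and they are nondecreasing in both $j$ and $r$. Put
\[
\eta=\frac{\eps}{C_2r_*\bar\Omega},\qquad L_0=\lceil C_2(\eta^{-2}+\bar\Omega^4)\rceil,\qquad d_r=\lceil C_2\bar\Omega\rceil L_{r-1},\qquad L_r=8^{d_r}.
\]
For $C_2$ large we have $\log_2\log_2L_r\le L_{r-1}$. Hence $\log^*L_{r_*}\le2r_*+\log^*L_0=o(\log^*L)$. We may therefore choose $L$ in our sequence with $L\ge100L_{r_*}$ and $L\ge4j_0$. For $L/4\le j\le L$ and $1\le r\le r_*$ define
\[
I_j^r=\big[\tau^r_{j+L_{r-1}},\ \tau^{r+1}_{j+L_r}\big].
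\]
For fixed $j$, these intervals have disjoint interiors.

\emph{Step 2: good blocks.} Fix $r$ and write $d=d_r$. Let $J^+$ be the least multiple of $L_r/2$ which is at least $J$. Call $J\in(L/2,L]$ \emph{good} if
\[
\Omega_{J-1}+\Omega_J\le20\bar\Omega,\qquad \sum_{J-L_{r-1}<j\le J}\Omega_j\le10\bar\Omega L_{r-1},\qquad \Theta_{J,d}(\tau^{r+1}_{J^+})\le2^{1-d}.
\]
By Chebyshev's inequality, each of the first two conditions fails for at most $L/10$ values of $J$. At any one time, $\sum_J(\Theta_{J,d}-2^{-d})\lesssim1$ by \eqref{eq:B} and Lemma \ref{lem:static}(b). So for each value of $J^+$, the third condition fails for $O(2^d)$ values of $J$. There are at most $2L8^{-d}$ values of $J^+$, so for $C_2$ large it fails at most $L/10$ times. At least $L/5$ values of $J$ are therefore good.

\emph{Step 3: the cost of one range.} Let $J$ be good. On $[\tau_J^r,\tau_J^{r+1}]$ the function $R_J$ changes by $\eps/r_*$. By \eqref{eq:flux}, for $C_2$ large, there is a time $t$ in this interval with $e_J(t)\ge\eta$. At that time $dE$ gives mass at least $\eta$ to a set $\{c\eta\le2^{-J}\lambda\le(c\eta)^{-1}\}$, with $c\sim1$. Since $\Theta_{J,d}\ge\Phi_J\gtrsim B_{J-1}$, we get $\log\Theta_{J,d}(t)\gtrsim-\eta^{-2}$.

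Apply Lemma \ref{lem:backward} on $[t,\tau^{r+1}_{J^+}]$ and use the three conditions of Step 2:
\[
d\lesssim\sum_{j=J-d}^{J-L_{r-1}}\int_t^{\tau^{r+1}_{J^+}}\omega_j\,dt'+\bar\Omega L_{r-1}+d^{3/4}\bar\Omega+\eta^{-2}.
\]
Each of the last three terms is at most $C_2^{-1/4}d$. We now fix $C_2$ so large that they can be absorbed. For $j$ in the sum we have $j+L_{r-1}\le J$ and $J^+\le j+L_r$, so $[t,\tau^{r+1}_{J^+}]\subset I_j^r$. Thus
\[
\sum_{j=J-d}^{J}\int_{I_j^r}\omega_j\,dt\gtrsim d .
\]
Sum this over the good $J$. Each $j$ occurs at most $d+1$ times, so
\[
\sum_{L/4\le j\le L}\int_{I_j^r}\omega_j\,dt\gtrsim L .
\]

\emph{Step 4: summing the ranges.} Sum over $1\le r\le r_*$ and use the disjointness from Step 1. We obtain $L\bar\Omega\gtrsim r_*L\ge C_1\bar\Omega L$, which is false for $C_1$ large.
\end{proof}

\section{Implications for Global Existence}\label{sec:global}

\subsection{A Sum Rule}

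Let $\rho\in C^1(I)$ with $0<\rho_-\le\rho\le\rho_+$, and let $T(\lambda)$ be the transfer matrix across $I$ of the scalar system
\begin{equation}\label{eq:ode}
p'=\lambda q,\qquad q'=-\lambda\rho p .
\end{equation}
It is entire in $\lambda$ and has determinant $1$. For real $\lambda$ we have $\norm{T(-\lambda)}=\norm{T(\lambda)}=\norm{T(\lambda)^{-1}}\ge1$. Gronwall's inequality in the variables $\rho^{1/4}p\pm i\rho^{-1/4}q$ gives
\begin{equation}\label{eq:type}
\norm{T(\lambda)}\le C_\rho\,e^{\tau|\operatorname{Im}\lambda|},\qquad\tau=\int_I\sqrt\rho\,dt .
\end{equation}
The constant $C_\rho$ depends on $\rho'$, but it does not enter the next two lemmas.

\begin{lemma}\label{lem:sum}
With a constant depending only on $\rho_\pm$,
\[
K_j(\rho;I)\lesssim1+\int_\R\frac{2^j\log\norm{T(\lambda)}}{\lambda^2+4^j}\,d\lambda .
\]
\end{lemma}

\begin{proof}
Let $\kappa=2^j$, and solve $h'=\kappa(\rho-h^2)$ with $h=\sqrt{\rho_-}$ at the left endpoint. Then $\rho_-\le h^2\le\rho_+$. Testing $K_j$ with $h^2$ gives
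\[
K_j\lesssim\kappa\int_I\frac{(h-\sqrt\rho)^2}h\,dt=2\kappa\Big(\int_Ih\,dt-\tau\Big)+\int_I\frac{h'}h\,dt .
\]
The last integral is $O(1)$. The vector $(i,h)\exp(\kappa\int^t h)$ solves \eqref{eq:ode} with $\lambda=i\kappa$, so $\kappa\int_Ih\le\log\norm{T(i\kappa)}+O(1)$. By \eqref{eq:type}, the function $\log\norm{e^{i\tau\lambda}T(\lambda)}$ is subharmonic and bounded above in the upper half plane. Its value $\log\norm{T(i\kappa)}-\kappa\tau$ at $i\kappa$ is therefore at most the Poisson integral of $\log\norm T$.
\end{proof}

The next lemma recovers $T$ from its values at the points $\lambda_k$. It is proved in Section \ref{app:sample}.

\begin{lemma}\label{lem:sample}
There are $t_0,c,C>0$, depending only on $\ell$ and $\rho_+$, such that if $|I|\le t_0$, then
\[
\norm{T(\lambda)}\le C\sup_k\norm{T(\lambda_k)}\exp\big(-c\,\big||\lambda|-\lambda_k\big|^{9/10}\big)\qquad(\lambda\in\R).
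\]
\end{lemma}

\subsection{Thick Data}

\begin{proof}[Proof of Theorem \ref{thm:thick}]
Let $H$ be the energy of the datum. Since $(u_0,-u_1)$ is also thick, we consider only $t\ge0$. Constants may now depend on $m$, $A$, the datum and a fixed final time, but not on the parameters $\Lambda$ and $J$ below.

\emph{Step 1: approximate solutions.} For large $\Lambda\in\mathbb N$, project the datum onto the spectral subspace where $A^{1/2}\le\Lambda$, and solve there
\[
u_\Lambda''+\rho_\Lambda Au_\Lambda=0,\qquad\rho_\Lambda=m(\sigma_\Lambda)+\delta\tanh S_\Lambda',\qquad\delta=\Lambda^{-1/2}.
\]
Here $S_\Lambda=\norm{A^{1/2}u_\Lambda}^2$, $P_\Lambda=\norm{u_\Lambda'}^2$, $\sigma_\Lambda=\Sigma(S_\Lambda,P_\Lambda)$, and $S_\Lambda'$ stands for $2\ip{Au_\Lambda}{u_\Lambda'}$. The friction term prevents persistent oscillation near the cutoff.

Extend $m$ to negative arguments. By the implicit function theorem, $\Sigma$ and $R$ extend to a neighborhood of their domain, so this is a locally Lipschitz ODE. Since $P_\Lambda'=-\rho_\Lambda S_\Lambda'$, \eqref{eq:R} gives
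\[
R(S_\Lambda,P_\Lambda)'=\frac{\delta S_\Lambda'\tanh S_\Lambda'}{2\sqrt{m(\sigma_\Lambda)}}\ge0 .
\]
Hence $R\ge0$, that is $\cE\le H$, persists, and the solution is global. The functions $\rho_\Lambda$ are $C^1$ and have uniform positive upper and lower bounds. Since $R$ is bounded, the same identity gives $\int|\sigma_\Lambda'|\,dt\lesssim\delta^{-1}$ up to the final time. Trivially, $|\rho_\Lambda'|\lesssim\Lambda^2$.

Fix $I=[t_1,t_2]$ of length at most $t_0$, and let $T$ be the transfer matrix of $\rho_\Lambda$ across $I$. Apply Gronwall's inequality to $q^2+m(\sigma_\Lambda)p^2$ and to $q^2+\rho_\Lambda p^2$. For real $\lambda$ this gives $\log\norm{T(\lambda)}\lesssim\min(\delta|\lambda|+\delta^{-1},\Lambda^2)$. Treating $|\lambda|\le\Lambda^{5/2}$ and $|\lambda|\ge\Lambda^{5/2}$ separately, we find
\begin{equation}\label{eq:top}
\log\norm{T(\lambda)}\lesssim|\lambda|^{4/5}\qquad(|\lambda|\ge\Lambda/4).
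\end{equation}

\emph{Step 2: the energy bounds the amplification.} Let $T_t$ be the transfer matrix across $[0,t]$, and let $U_k(t)$ be the matrix attached to $(u_\Lambda,u_\Lambda')(t)$. We have $\lambda_k\sim k$ and $\norm{\partial_\lambda T_t}\lesssim e^{C|\lambda|}$. So the choice of the vectors $\psi_k^i$ gives
\[
T_t(\lambda_k)U_k=U_k(t)+O(e^{Ck-k^2})\qquad(\lambda_k\le\Lambda/2).
\]
For these $k$, let $b_k$ be the maximum of $\norm{T_t(\lambda_k)U_k}$ over $t\in\{0,t_1,t_2\}$. Bessel's inequality and $\cE\le H$ give $\sum b_k^2\lesssim1$. Now $T=T_{t_2}T_{t_1}^{-1}$ and $\norm{U_k^{-1}}=\norm{U_k}/|\det U_k|$. Hence, for $k\ge k_0$ with $\lambda_k\le\Lambda/2$,
\begin{equation}\label{eq:samples}
\norm{T(\lambda_k)}\le\frac{b_k^4}{|\det U_k|^2}\lesssim k^{16}.
\end{equation}
For $k<k_0$ we simply have $\norm{T(\lambda_k)}\lesssim1$. In Lemma \ref{lem:sample}, \eqref{eq:top} shows that the terms with $\lambda_k>\Lambda/2$ are $O(1)$ when $|\lambda|\le\Lambda/4$. Therefore
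\begin{equation}\label{eq:middle}
\norm{T(\lambda)}\lesssim(1+|\lambda|)^{16}\qquad(|\lambda|\le\Lambda/4).
\end{equation}

Fix a large $J$, put $\lambda_*=\frac12\lambda_{2^J}\sim2^J$, and take $\Lambda\ge4\lambda_*$. For $|\lambda|\le\lambda_*$, all terms with $k>2^J$ in Lemma \ref{lem:sample} are $O(1)$. For $k_0\le k\le2^J$, \eqref{eq:samples} gives
\[
\norm{T(\lambda_k)}^{1/12}\le(kJb_k^2)^{1/6}(kJ|\det U_k|)^{-1/6}\le1+kJb_k^2+(kJ|\det U_k|)^{-1/3}.
\]
Bounding the supremum in Lemma \ref{lem:sample} by a sum, we obtain
\[
\frac1J\int_{|\lambda|\le\lambda_*}\norm{T(\lambda)}^{1/12}\frac{d\lambda}{1+|\lambda|}\lesssim1+\frac1J\sum_{k=k_0}^{2^J}\frac{\norm{T(\lambda_k)}^{1/12}}k\lesssim1+\fS_J .
\]
By Jensen's inequality,
\begin{equation}\label{eq:bottom}
\int_{|\lambda|\le\lambda_*}\log\norm{T(\lambda)}\frac{d\lambda}{1+|\lambda|}\lesssim J\log(2+\fS_J).
\end{equation}
Now sum Lemma \ref{lem:sum} over $1\le j\le J$. The sum of the kernels is $\lesssim\min((1+|\lambda|)^{-1},2^J\lambda^{-2})$. Use \eqref{eq:bottom}, \eqref{eq:middle} and \eqref{eq:top} on the three ranges of $\lambda$:
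\begin{equation}\label{eq:entropy}
\sum_{j=1}^JK_j(\rho_\Lambda;I)\lesssim J\log(2+\fS_J)+2^J\Lambda^{-1/5}.
\end{equation}

\emph{Step 3: the limit.} By thickness and \eqref{eq:entropy}, $2^{-J}\limsup_\Lambda K_J(\rho_\Lambda;I)\to0$ along a sequence of $J$. So for large $\Lambda$, the functions $\rho_\Lambda$ lie as close as we like in $L^2(I)$ to a bounded subset of $W^{1,2}(I)$. They are therefore precompact in $L^2(I)$. Along a diagonal subsequence, $\rho_\Lambda\to\rho$ in $L^2_{\rm loc}([0,\infty))$ and almost everywhere. Then $\sigma_\Lambda\to\sigma:=m^{-1}(\rho)$ almost everywhere. Each $K_j$ is continuous on $L^2(I)$, so \eqref{eq:entropy} shows that $\rho$ satisfies \eqref{eq:crit} on every interval of length at most $t_0$.

By Gronwall's inequality, each bounded spectral projection of $(u_\Lambda,u_\Lambda')$ converges in $\cX$, locally uniformly in time. The limit $(u,u')$ is weakly continuous, has the prescribed datum, satisfies $\cE\le H$, and solves $u''+\rho Au=0$. Moreover $u_\Lambda\to u$ in $\cH$ and $u_\Lambda'\rightharpoonup u'$ at each time. So we may pass to the limit, in distributions, in
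\[
\ip{u_\Lambda}{u_\Lambda'}'=P_\Lambda-\rho_\Lambda S_\Lambda=\Psi(\sigma_\Lambda)+O(\delta).
\]
Since $\ip u{u'}'=P-\rho S$, we obtain \eqref{eq:Psi} almost everywhere. Also $S\le\liminf S_\Lambda\le\sigma$. Thus $\sigma=\Sigma(S,P)$ almost everywhere, and $u$ is a relaxed solution at level $H$. Applying Theorem \ref{thm:cascade} on $[0,t_0]$, $[t_0,2t_0]$, and so on completes the proof.
\end{proof}

\subsection{Almost Every Datum}

\begin{proof}[Proof of Theorem \ref{thm:ae}]
Let $J_1=2$ and $J_{i+1}=2^{J_i}$, so that $\log^*J_i=i$. Define $w_k>0$ and $y$ by
\[
w_k^2=\frac1{k^2}+\sum_{i:\ k\le2^{J_i}}\frac1{i^2kJ_i},\qquad y=\Big(\sum_kw_kA^{-1/2}\psi_k^1,\ \sum_kw_k\psi_k^2\Big).
\]
Then $\sum w_k^2\lesssim1+\sum i^{-2}<\infty$, so $y\in\cX$, and $U_k(y)$ is $w_k$ times the identity. Hence
\[
\det U_k(x+\theta y)=w_k^2\,\pi_k(\theta)
\]
for a monic quadratic polynomial $\pi_k$. Factoring $\pi_k$ and using Cauchy--Schwarz gives $\int_Q|\pi_k|^{-1/3}d\theta\le C_Q$ on each bounded interval $Q$, uniformly in $k$.

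It follows that $\sum k^{-2}|\pi_k(\theta)|^{-1/3}<\infty$ for almost every $\theta$. For such $\theta$ we have $|\det U_k|\gtrsim_\theta k^{-8}$, which is the first condition for thickness, with $k_0=1$. Next, $kJ_iw_k^2\ge i^{-2}$ for $k\le2^{J_i}$, so
\[
i^{-2/3}\,\fS_{J_i}\le\frac1{J_i}\sum_{k=k_0}^{2^{J_i}}\frac{|\pi_k(\theta)|^{-1/3}}k .
\]
The integral of the right side over $Q$ is bounded in $i$. By Fatou's lemma, $\liminf_ii^{-2/3}\fS_{J_i}<\infty$ for almost every $\theta$. Along a subsequence we then have $\log(2+\fS_{J_i})=O(\log i)=o(\log^*J_i)$. So $x+\theta y$ is thick, and Theorem \ref{thm:thick} applies.

If $x\in\dom A\times\dom A^{1/2}$, then $\norm{U_k(x)}=o(1/k)=o(w_k)$, so $\pi_k(\theta)\to\theta^2$. For every $\theta\ne0$, both conditions then hold with $k_0$ large.
\end{proof}

\section{Remarks on Uniqueness and Smooth Data}\label{sec:remarks}

All our estimates concern a single solution. They do not address the resonance in the linearized equation found in \cite[Section 5]{Martinez}, and we prove neither uniqueness nor continuous dependence. Uniqueness is also left open in \cite{CKV} for the integrable model.

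Thick data have no Sobolev regularity beyond the energy space, so Theorem \ref{thm:ae} does not decide global existence for smooth data. Theorem \ref{thm:cascade} does apply to such data. A conservative solution on $[0,t_*)$ extends by weak continuity to a relaxed solution on $[0,t_*]$. If it has no strong limit in $\cX$ at $t_*$, then \eqref{eq:crit} must fail, and in particular $\rho\notin B^{1/2}_{2,\infty}(0,t_*)$.

Finally, the proof uses the sign of $m'$ in Lemma \ref{lem:static}, and the multiplicity in \eqref{eq:A} to invert $U_k$. It does not cover decreasing $m$, or real scalar solutions on a domain with simple spectrum.

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:static}}\label{app:static}

\emph{Step 1: reductions.} Put $a_0=a-S$ and $b_0=b-P$, so that
\[
X=a_0+\Big\langle\frac A{A+\zeta}p,p\Big\rangle,\qquad Y=b_0+\Big\langle\frac A{A+\zeta}q,q\Big\rangle .
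\]
Since $M$ is convex,
\[
P_j+\rho_j(\sigma_j-S_j)+M(\sigma_j)=H\ge P+M(S)\ge P_j+M(\sigma_j)+\rho_j(S-\sigma_j).
\]
Hence $S\le2\sigma_j$. Let $\gamma=2\rho_j/m'(\sigma_j)-\sigma_j$, so that $\gamma\gtrsim1$ by \eqref{eq:m}. Then $a_0\ge\gamma$. Using $P\le H$ and $M(\sigma_j)\le\rho_j\sigma_j$, we also get $b_0\ge\rho_j\gamma$. Thus $a_0\sim b_0\sim1$.

On $\mathcal D$ we have $|\mu+\zeta|\sim\mu+|\zeta|$ for $\mu\ge0$, which gives the upper bounds in (a). Now keep $a_0,b_0,\rho_j,p,q$ fixed, and approximate $A$ by positive simple functions of $A$. By dominated convergence, it suffices to prove the remaining statements, with uniform constants, when $A$ has finite spectrum in $(0,\infty)$. We assume this from now on.

\emph{Step 2: Stieltjes functions.} Let $\cS$ be the cone of functions
\[
F(\zeta)=F(\infty)+\int\frac{d\nu_F(\mu)}{\mu+\zeta},
\]
where $F(\infty)\ge0$ and $\nu_F\ge0$ has compact support in $(0,\infty)$. Then $\widehat F(s)=\int e^{-s\mu}d\nu_F$ and $\int\mu^{-1}d\nu_F\le F(0)$. We use the following standard consequence of the Herglotz representation; see \cite{SSV}. Suppose $F$ is holomorphic off a compact subset of $(-\infty,0)$, including at infinity, and is nonnegative on $[0,\infty]$. Then $F\in\cS$ if and only if $\operatorname{Im}F\le0$ in the upper half plane, and also if and only if $zF(-z^2)$ has nonnegative imaginary part there.

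In particular, if $F_1,F_2\in\cS$ are positive at infinity, then $\sqrt{F_1F_2}$, $\log(F_1/F_1(\infty))$ and $1/F_1(\infty)-1/F_1$ belong to $\cS$. Also $|F|\ge\cos(3\pi/8)F(\infty)$ on $\mathcal D$, since the arguments of all terms in $F$ lie between $0$ and $-\arg\zeta$.

Let $\zeta=-z^2$, and let $p_\lambda,q_\lambda$ be the components of $p,q$ in the eigenspaces of $A^{1/2}$. By partial fractions,
\[
\mathbf Y(z):=z\begin{pmatrix}X&zV\\zV&Y\end{pmatrix}=z\begin{pmatrix}a_0&0\\0&b_0\end{pmatrix}+\mathbf C+\sum_{\lambda,\pm}\frac{\lambda^2/2}{\pm\lambda-z}\begin{pmatrix}\norm{p_\lambda}^2&\pm\ip{p_\lambda}{q_\lambda}\\ \pm\ip{p_\lambda}{q_\lambda}&\norm{q_\lambda}^2\end{pmatrix},
\]
where $\mathbf C$ is a constant real symmetric matrix. So $\mathbf Y$ has positive definite imaginary part for $\operatorname{Im}z>0$. The same is then true of
\[
-\mathbf Y^{-1}=\frac{-1}{zD^2}\begin{pmatrix}Y&-zV\\-zV&X\end{pmatrix},\qquad D^2=XY+\zeta V^2 .
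\]
The negative reciprocals of its diagonal entries show that $D^2/X$ and $D^2/Y$ belong to $\cS$, with values $b_0$ and $a_0$ at infinity. Hence $D=\sqrt{X\cdot D^2/X}\in\cS$ and $D(\infty)=\sqrt{a_0b_0}$. This proves (a) and the stated properties of $\widehat D$.

We can now write
\[
\frac X{D^2}=\frac1{b_0}-\int\frac{d\nu_1}{\mu+\zeta},\qquad\frac Y{D^2}=\frac1{a_0}-\int\frac{d\nu_2}{\mu+\zeta},\qquad\frac V{D^2}=\int\frac{d\varpi}{\mu+\zeta},
\]
where $\nu_1,\nu_2\ge0$. Let $\nu=\nu_1+\nu_2$. The coefficient of $(\sqrt\mu-z)^{-1}$ in $-\mathbf Y^{-1}$ is a positive semidefinite matrix. Its diagonal entries are $\nu_2(\{\mu\})/2\mu$ and $\nu_1(\{\mu\})/2\mu$, and its off-diagonal entry is $\varpi(\{\mu\})/2\sqrt\mu$. Together with the values at $\zeta=0$, this gives
\begin{equation}\label{eq:varpi}
|d\varpi|\le\mu^{-1/2}d\nu,\qquad\int\frac{d\nu}\mu\lesssim1 .
\end{equation}

\emph{Step 3: products, and the proof of (b).} The transform of a product is
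\[
\widehat{F_1F_2}=F_1(\infty)\widehat F_2+F_2(\infty)\widehat F_1+\widehat F_1*\widehat F_2 ,
\]
where $*$ is convolution on $[0,\infty)$. In particular, products of functions in $\cS$ have nonnegative transforms. For $\mu,\tilde\mu>0$, let $\mu_-$ and $\mu_+$ be their minimum and maximum, and let $f_s=\int_0^se^{-r\mu-(s-r)\tilde\mu}dr$. Directly from this formula, for $0<\eps\le1/2$,
\begin{equation}\label{eq:f}
\mu_+f_s\le(1+s\mu_-)e^{-s\mu_-},\qquad f_s\le2e^{-\eps s\mu_-}f_{(1-\eps)s},
\end{equation}
and
\begin{equation}\label{eq:g}
\Big(\frac\zeta{(\mu+\zeta)(\tilde\mu+\zeta)}\Big)^\wedge(s)=e^{-s\mu_+}-\mu_-f_s .
\end{equation}
If $F_1,F_2\in\cS$ and $F_1(0),F_2(0)\lesssim1$, the first inequality in \eqref{eq:f} gives
\begin{equation}\label{eq:product}
\widehat{F_1F_2}(s)\lesssim\eps^{-1}(\widehat F_1+\widehat F_2)((1-\eps)s).
\end{equation}

The formulas for $X/D^2$ and $Y/D^2$ show that $\widehat X\le\widehat{D^2}/b_0$ and $\widehat Y\le\widehat{D^2}/a_0$. Since $\beta=\widehat X+\widehat Y$, \eqref{eq:product} yields $\beta(s)\lesssim\widehat D(s/2)$.

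Conversely, $2D(\infty)\widehat D\le\widehat{D^2}=\widehat{XY}+\widehat{\zeta V^2}$. The first term is $\lesssim\beta(s/2)$ by \eqref{eq:product}. For the second, $V$ is the integral of $(\lambda^2+\zeta)^{-1}$ against a measure bounded by $\lambda\,dE$. By \eqref{eq:f},
\[
\sqrt{\mu_-\mu_+}\,(e^{-s\mu_+}+\mu_-f_s)\le\mu_+e^{-s\mu_+}+\mu_-(1+s\mu_-)e^{-s\mu_-}.
\]
So \eqref{eq:g} gives $|\widehat{\zeta V^2}(s)|\lesssim\beta(s/2)$. This proves (b).

\emph{Step 4: the proof of (c).} Let $\cL=\log(D/D(\infty))\in\cS$ and $\widehat\nu(s)=\int e^{-s\mu}d\nu$. We claim that $\widehat\nu\lesssim\widehat\cL$. Indeed, with $h=D^2/(b_0X)-1\in\cS$,
\[
2\cL=\log\frac X{a_0}+\log(1+h)=\log\frac X{a_0}+\frac h{1+h}+\int_0^1r\Big(\frac h{1+rh}\Big)^2dr .
\]
All three terms on the right have nonnegative transforms, and $h/(1+h)=b_0\int(\mu+\zeta)^{-1}d\nu_1$. This bounds the contribution of $\nu_1$, and $\nu_2$ is treated in the same way. Consequently,
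\[
N:=D(\infty)\widehat\nu+\widehat D*\widehat\nu\lesssim\widehat{D\cL}.
\]
Put $c_n=\widehat{\cL^n}(s)/n!\ge0$ for $n\ge1$, and expand $D=D(\infty)e^{\cL}$. This gives
\[
\widehat D\sim\sum c_n,\qquad\widehat{D\cL}\sim\sum nc_n,\qquad\widehat{D^2}\sim\sum2^nc_n .
\]
Since $n\lesssim2^{n/4}$, H\"older's inequality and \eqref{eq:product} give
\begin{equation}\label{eq:N}
N(s)\lesssim\widehat D(s)^{3/4}\,\widehat{D^2}(s)^{1/4}\lesssim\eps^{-1/4}\widehat D((1-\eps)s).
\end{equation}

Finally, write $\zeta V/D=\int\zeta D(\zeta)(\mu+\zeta)^{-1}d\varpi(\mu)$. By \eqref{eq:varpi} and \eqref{eq:g},
\begin{align*}
\big|(\zeta V/D)^\wedge(s)\big|\le{}&D(\infty)\int\mu^{1/2}e^{-s\mu}d\nu(\mu)\\
&+\iint\Big(\mu_-^{1/2}f_s+\mu^{-1}\mu_+^{1/2}e^{-s\mu_+}\Big)d\nu(\mu)\,d\nu_D(\tilde\mu).
\end{align*}
Use $r^{1/2}e^{-\eps sr}\lesssim(\eps s)^{-1/2}$, the second inequality in \eqref{eq:f}, and $\int\mu^{-1}d\nu\lesssim1$. They bound the right side by a constant times $(\eps s)^{-1/2}(N+\widehat D)((1-\eps)s)$. Inserting \eqref{eq:N}, we obtain the bound $\eps^{-3/4}s^{-1/2}\widehat D((1-\eps)^2s)$. Replacing $\eps$ by $\eps/2$ proves (c). \qed

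\subsection{Proof of Lemma \ref{lem:sample}}\label{app:sample}

We use Peetre's maximal function \cite{Peetre}, with a subexponential weight. Let $0<\tau_0\le1/\ell$ be small, to be fixed below, and put $t_0=\tau_0/\sqrt{\rho_+}$. By \eqref{eq:type}, $T$ is bounded on $\R$ and its Fourier transform is supported in $[-\tau_0,\tau_0]$. Let $g$ be the inverse Fourier transform of a Gevrey cutoff which equals $1$ near $[-1,1]$, chosen so that $|\partial g(x)|\lesssim e^{-2|x|^{9/10}}$. Then $\partial_\lambda T=\tau_0^2(\partial g)(\tau_0\,\cdot)*T$.

Let $\varphi(x)=\exp(-|\tau_0x|^{9/10})$, so that $\varphi(x+\tilde x)\ge\varphi(x)\varphi(\tilde x)$. Fix $\lambda\in\R$, and put
\[
T^*=\sup_{\mu\in\R}\norm{T(\mu)}\varphi(\lambda-\mu)<\infty .
\]
The convolution formula gives $\norm{\partial_\lambda T(\mu)}\varphi(\lambda-\mu)\le C\tau_0T^*$ for all real $\mu$, with an absolute constant $C$. Every real $\mu$ lies within $\ell$ of some $\pm\lambda_k$, and $\varphi$ changes by at most a factor $e$ over that distance. Hence
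\[
T^*\le e\sup_{k,\pm}\norm{T(\lambda_k)}\varphi(\lambda\mp\lambda_k)+Ce\,\tau_0\ell\,T^* .
\]
Choose $\tau_0$ so that the last term can be absorbed. Since $\norm{T(\lambda)}\le T^*$, the lemma follows. \qed

\end{document}
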